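\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\av}[1]{\langle#1\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{estimate}{Estimate}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Error estimates for asymmetric particle systems]
{Error estimates for hydrodynamic limits of asymmetric particle systems
to degenerate convection-diffusion equations}
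\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study asymmetric zero-range and exclusion processes in $d$ dimensions at
times of order $N$, on the spatial scale $N$ along the drift and on any scale
between $\sqrt N$ and $N$ across it. We prove that the hydrodynamic limit is
the entropy solution of a convection-diffusion equation with diffusion in the
transverse directions only. The error in the $\ell^1$ Wasserstein distance is
$\mathcal O(N^{-\alpha})$ for an explicit $\alpha>0$, also after shocks have
formed. Under pure Euler scaling every $\alpha<d/(4d+8)$ is admissible. For
comparison, Rezakhanlou's Euler limit comes without a rate, and earlier
derivations of the transverse diffusion require profiles that are constant
along the drift.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Driven lattice gases serve as microscopic models of traffic, queueing networks
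and ionic conduction. Particles jump at random in a preferred direction and
interact with their neighbours, and on large scales their density is expected
to solve a deterministic equation. For asymmetric zero-range and exclusion
processes on $\Z^d$ this is a theorem of Rezakhanlou \cite{Re}. When space and
time are both rescaled by $N$ (Euler scaling), the density converges to the
entropy solution of a scalar conservation law.

Two issues are left open by that theorem. The first is the rate of
convergence. Quantitative hydrodynamic limits are known for several diffusive
models \cite{DMOW,FGW,JM,MMM}, but, as pointed out in \cite[Section 1.1]{MMM},
these results rely on the regularity of the limit and exclude shocks. Much
more is known for special one-dimensional models, such as the totally
asymmetric exclusion process. In dimension $d\ge2$ we know of no published
rate beyond shocks.

The second issue is that the flux is parallel to the drift, so the Euler limit
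shows no motion across it. In the transverse directions the particles travel a
distance of order $\sqrt N$. Benois, Koukkous and Landim \cite{BKL} and Landim,
Sued and Valle \cite{LSV} derived the corresponding diffusion for profiles that
are constant along the drift. For such profiles the convection drops out and
no shocks form. We are not aware of a limit theorem that retains both effects.

This paper addresses both issues. Fix $1\le k\le d$ and write
$x=(x',x'')\in\R^k\times\R^{d-k}$. The particles jump according to a kernel $p$
whose drift $\gamma=\sum_z zp(z)$ satisfies $\gamma''=0$. They live on a torus
with $N$ sites in each of the first $k$ directions and $M$ sites in the others,
where $\sqrt N\le M\le N$, and time is accelerated by $N$. The expected
equation is
\begin{equation}\label{eq:main}
  \begin{cases}
  \partial_tu+\gamma\cdot\nabla f(u)=\lambda\Delta_aA(u), & t>0,\ x\in\T^d,\\
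  u(0,x)=u^0(x), & x\in\T^d,
  \end{cases}
\end{equation}
where $\lambda=N/M^2\in(0,1]$, $\Delta_a=\operatorname{div}(a\nabla)$, and
$a=\frac12\sum_zp(z)\,z''\otimes z''$. Here $z''$ is identified with $(0,z'')$.
For $k=d$ we have $a=0$, and this is Rezakhanlou's setting. For the exclusion
process $f(u)=u(1-u)$ and $A(u)=u$, so \eqref{eq:main} is the Burgers equation
with transverse viscosity.

There is no diffusion along $\gamma$, and solutions of \eqref{eq:main} may
develop shocks. Entropy solutions were introduced by Kru\v{z}kov \cite{Kr} for
conservation laws. The theory was extended to degenerate diffusion by Carrillo
\cite{Ca}, to partial diffusion by Escobedo, V\'azquez and Zuazua \cite{EVZ},
and to general anisotropic equations by Chen and Perthame \cite{CP,CP2}. For
monotone difference schemes, Kuznetsov \cite{Ku} proved the rate $1/2$ in the
absence of diffusion. Karlsen, Risebro and Storr{\o}sten \cite{KRS} proved the
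rate $1/3$ for degenerate convection-diffusion equations in one dimension.

Let $\mu_t$ be the law of the particle system, $\nu[u]$ the local equilibrium
measure with density profile $u$, and $W$ the Wasserstein distance associated
with the normalized $\ell^1$ norm on configurations, which was used in
\cite{MMM}. We ask for $\alpha>0$ and $C$, independent of $N$ and $M$, such that
\begin{equation}\label{eq:goal}
  W(\mu_t,\nu[u(t)])\le W(\mu_0,\nu[u^0])+CN^{-\alpha},\qquad 0\le t\le T.
\end{equation}

Let us explain what stands in the way. Rezakhanlou obtains Kru\v{z}kov's
inequalities by coupling the process with a copy in equilibrium. This requires
that the two copies become locally ordered, which is proved by a qualitative
argument. When diffusion is present, the known uniqueness proofs also need the
parabolic dissipation. Put $q(u,c)=\sign(u-c)(f(u)-f(c))$ and
$|\beta|_a^2=a\beta\cdot\beta$. Two solutions $u(t,x)$ and $\tilde u(s,y)$
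formally satisfy
\begin{equation}\label{eq:square}
\begin{split}
  &(\partial_t+\partial_s)\abs{u-\tilde u}
  +\gamma\cdot(\nabla_x+\nabla_y)q(u,\tilde u)\\
  &\qquad-\lambda(\nabla_x+\nabla_y)\cdot a(\nabla_x+\nabla_y)\abs{A(u)-A(\tilde u)}\\
  &\quad=-\lambda\sign'(A(u)-A(\tilde u))\,
  \abs{\nabla_xA(u)-\nabla_yA(\tilde u)}_a^2 .
\end{split}
\end{equation}
The main idea of \cite{KRS} is to reproduce this square, mixed term included,
when $u$ is a discrete approximation for which the chain rule fails, and
$\tilde u$ is a smooth viscous solution. For a particle configuration even the
gradient in \eqref{eq:square} has no useful meaning.

We nevertheless carry this idea over to particles, and prove \eqref{eq:goal}
for
\[
  \alpha<\frac{d}{4d+8}\quad(k=d),\qquad
  \alpha<\frac{d}{10d+12}\quad(k<d,\text{ zero-range}),\qquad
  \alpha<\frac1{40}\quad(k<d,\text{ exclusion}).
\]
The hypotheses are given in Theorems \ref{thm:zr} and \ref{thm:ex}. We do not
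claim that these exponents are optimal.

Two observations make the proof work. First, if $\nabla_yA(\tilde u)$ is frozen
at a value $\beta$, the square in \eqref{eq:square} is the dissipation of $u$
relative to an affine function with slope $\beta$. Such a function is the
fugacity of a product measure that is locally stationary, or nearly so. The
square can therefore be realized by a coupling, without differentiating the
configuration. Comparison with functions of the diffusive variables goes back
to \cite{EVZ}, and couplings with inhomogeneous stationary measures appear, for
instance, in \cite{CEK}. Second, we do not wait for the dynamics to order the
two copies. At each time we choose an optimal coupling, and optimality forces
it to be nearly ordered. The remaining errors are controlled by the entropy
production, as in \cite{GPV}. This bound plays the part of the weak $BV$
estimate in finite volume theory \cite{CCL}.

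Section \ref{sec:prelim} collects what we need about viscous approximations
and entropy solutions. Section \ref{sec:zr} introduces the zero-range process
and its a priori estimates, and Section \ref{sec:error} proves the error
estimate for it. Section \ref{sec:ex} gives the changes needed for exclusion
processes. Some remarks follow in Section \ref{sec:final}.

\section{Preliminary material}\label{sec:prelim}

Throughout, $p$ is a finitely supported probability on $\Z^d\setminus\{0\}$
with $\gamma''=0$ and $p(z)+p(-z)>0$ for each unit vector $z$. Thus $a$ is
positive definite in the transverse variables. If $k=d$ we set $M=N$. In both
models $f$ and $A$ are smooth and Lipschitz on the range of densities, which
is $[0,\infty)$ or $[0,1]$, and $A'$ is bounded below by a positive constant.
We write $B=A^{-1}$. The initial density takes values in this range, and we
assume that
\begin{itemize}
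\item[(i)] $u^0\in L^\infty(\T^d)\cap BV(\T^d)$;
\item[(ii)] $\Delta_aA(u^0)$ is a finite measure.
\end{itemize}
Condition (ii) is void if $k=d$.

Fix an integer $m\ge3$ and a mollifier $\rho=c\rho_0^m$ with unit integral,
where $\rho_0\in C_c^\infty(-1,1)$ is even and $0\le\rho_0\le1$. Put
$\rho_r=r^{-1}\rho(\cdot/r)$. The letter $C$ denotes constants that may depend
on the model, $u^0$, $T$ and $m$, but not on $N$, $M$, $r$, or the block size
$\ell$ introduced below.

For small $r>0$ let $v^0=3r+(1-6r)A(u^0)*\rho_r^{\otimes d}$. Let $v$ be the
smooth solution of the uniformly parabolic problem
\begin{equation}\label{eq:visc}
  \partial_tB(v)+\gamma\cdot\nabla f(B(v))=\lambda\Delta_av+r^2\Delta v,
  \qquad v(0)=v^0 .
\end{equation}

\begin{lemma}\label{lem:visc}
We have $\min v^0\le v\le\max v^0$ and
\[
  \norm{\nabla v(t)}_{L^1}+\norm{\partial_tv(t)}_{L^1}\le C,\qquad
  \lambda\int_0^\infty\norm{\nabla''v}_{L^2}^2dt\le C,\qquad
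  \lambda\abs{\nabla''v}^2\le Cr^{-2}.
\]
\end{lemma}

\begin{proof}
The range of $v$ is given by the maximum principle. The $L^1$ contraction for
$B(v)$, applied to translates in space and time, bounds
$\norm{\nabla B(v)}_{L^1}$ and $\norm{\partial_tB(v)}_{L^1}$ by a multiple of
their initial values. These are bounded by (i) and (ii), since
$r^2\norm{\Delta v^0}_{L^1}\le Cr$. Multiplying \eqref{eq:visc} by $v$ gives the
$L^2$ bound.

For the last bound, set $t=r^2\tilde t$, $x'=r^2\tilde x'$ and
$x''=r(\lambda+r^2)^{1/2}\tilde x''$. In the new variables the equation reads
\[
  B'(v)\partial_{\tilde t}v+(f\circ B)'(v)\,\gamma\cdot\tilde\nabla v
  =\tilde\Delta'v+\frac{\lambda\tilde\Delta_av+r^2\tilde\Delta''v}{\lambda+r^2}.
\]
Its ellipticity constants and the $C^3$ norm of its initial data are bounded
independently of $r$ and $\lambda$. The local Krylov--Safonov and Schauder
estimates, up to the initial time \cite{Li}, give $|\tilde\nabla v|\le C$.
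\end{proof}

\begin{definition}
A bounded function $u$, continuous in time with values in $L^1(\T^d)$, is an
entropy solution of \eqref{eq:main} if $u(0)=u^0$, $\nabla''u\in L^2_{\rm loc}$,
and
\[
  \partial_tS(u)+\gamma\cdot\nabla f_S(u)-\lambda\Delta_aA_S(u)
  \le-\lambda S''(u)A'(u)\abs{\nabla u}_a^2
\]
in distributions for all convex $S\in C^2$, where $f_S'=S'f'$ and $A_S'=S'A'$.
\end{definition}

There is exactly one entropy solution, and the solution operator is an $L^1$
contraction \cite{Kr,CP,CP2}. By Lemma \ref{lem:visc} and lower semicontinuity
of the dissipation, $B(v)\to u$ in $C([0,T];L^1)$ for every $T$ as $r\to0$. In
particular, $t\mapsto u(t)$ is Lipschitz in $L^1$.

For a density field $U$, possibly random, a function $\psi(x)$, and a test
function $\varphi\in C_c^\infty((0,\infty)\times\T^d)$, define
\[
  \K[U;\psi,\varphi]=\E\iint\abs{U-B(\psi)}\partial_t\varphi
  +q(U,B(\psi))\,\gamma\cdot\nabla\varphi
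  +\lambda\abs{A(U)-\psi}\Delta_a\varphi\;dxdt .
\]

\begin{lemma}\label{lem:kato}
Let $\varphi\ge0$. Suppose that, near the support of $\varphi$, the function
$\psi$ is affine, independent of $x'$, and takes values in the domain of $B$.
Then $\K[u;\psi,\varphi]\ge0$.
\end{lemma}

\begin{proof}
Near the support of $\varphi$, $\psi$ solves the equation in \eqref{eq:visc}.
Subtract the two equations and multiply by $\sign(v-\psi)\varphi$. Kato's
inequality gives
$\K[B(v);\psi,\varphi]\ge-r^2\iint\abs{v-\psi}\Delta\varphi$. Now let $r\to0$.
\end{proof}

\section{Zero-range process}\label{sec:zr}

Let $\G=(\Z/N\Z)^k\times(\Z/M\Z)^{d-k}$ and $\Av_i=|\G|^{-1}\sum_{i\in\G}$. The
site $i$ has position $x_i=(i'/N,i''/M)$ and cell
$I_i=x_i+[0,1/N)^k\times[0,1/M)^{d-k}$. We identify functions on $\G$ with
functions that are constant on cells. A configuration is an element
$\eta\in\{0,1,\dots\}^\G$, and $\one_i$ denotes a single particle at $i$. The
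zero-range process has generator $NL$, where
\[
  L\Phi(\eta)=\sum_{i,z}p(z)g(\eta_i)
  \bigl(\Phi(\eta-\one_i+\one_{i+z})-\Phi(\eta)\bigr).
\]
We assume that
\begin{equation}\label{eq:g}
  g(0)=0,\qquad 0<g_-\le g(n+1)-g(n)\le g_+<\infty\quad\text{for }n\ge0 .
\end{equation}

The one-site law with fugacity $\psi\ge0$ gives $n$ a weight proportional to
$\psi^n/(g(1)\cdots g(n))$. Let $B(\psi)$ be its mean, and put $f=A=B^{-1}$.
Under this law $\E g=\psi$, $\operatorname{Var}(n)=\psi B'(\psi)$, and
$\operatorname{Cov}(n,g)=\psi$. Hence \eqref{eq:g} gives $g_-\le A'\le g_+$ and
$\operatorname{Var}(n)\le CB(\psi)$.

Let $\nu[\varrho]$ be the product of these laws with means $\varrho_i$. If
$\varrho$ is a function on $\T^d$, we use its cell averages. For weights
$\varphi_i\ge0$ and laws with finite first moments, set
\[
  W_\varphi(\mu,\mu')=\min_\pi\E_\pi\Av_i\varphi_i\abs{\eta_i-\xi_i},\qquad W=W_1,
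\]
where $\pi$ ranges over the couplings of $\mu$ and $\mu'$. The one-site laws
increase stochastically with the mean, so
$W_\varphi(\nu[\varrho],\nu[\varrho'])=\Av_i\varphi_i|\varrho_i-\varrho'_i|$.

We recall two standard facts \cite{KL}. In the basic coupling, two copies jump
together from $i$ to $i+z$ at rate $p(z)\min\{g(\eta_i),g(\xi_i)\}$, and the
copy with more particles at $i$ jumps alone at the remaining rate. Its
generator $\tilde L$ satisfies
\begin{equation}\label{eq:basic}
  \tilde L\sum_i\varphi_i\abs{\eta_i-\xi_i}
  \le\sum_i\abs{g(\eta_i)-g(\xi_i)}\sum_zp(z)(\varphi_{i+z}-\varphi_i).
\end{equation}
The dynamics preserves order and contracts $W$. Second, for
$\nu=\nu[B(\psi)]$ we have
$\E_\nu[g(\eta_i)\Phi(\eta-\one_i)]=\psi_i\E_\nu\Phi$, and therefore
\begin{equation}\label{eq:inv}
  \E_\nu L\Phi=\sum_iR_i\,\E_\nu[\Phi(\eta+\one_i)-\Phi(\eta)],\qquad
  R_i=\sum_zp(z)(\psi_{i-z}-\psi_i).
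\end{equation}

For the rest of this section $\mu_t$ is the law of the process started from
\begin{equation}\label{eq:mu0}
  \mu_0=\nu[B(v^0_i)],\qquad v_i^0=\text{the average of $v^0$ over $I_i$}.
\end{equation}
For an integer $2\le\ell<M$ let $Q_i=i+\{0,\dots,\ell-1\}^d$ and
$\av{h}_i=\ell^{-d}\sum_{j\in Q_i}h_j$. The local density is
$U_i=\av{\eta}_i$. To a law $\mu$ we associate the measures
$\mu^j(\zeta)=g(\zeta_j+1)\mu(\zeta+\one_j)$ and the numbers
\[
  D_i=\ell^{-d}\sum_{\{j,j'\}\subset Q_i,\ |j-j'|=1}\|\mu^j-\mu^{j'}\|,\qquad
  e_i=\ell^{-d/2}+\ell N^{-1/2}+\ell D_i .
\]
Here $\|\cdot\|$ is the total variation norm. We write $D_i(t)$ and $e_i(t)$
when $\mu=\mu_t$.

\begin{lemma}\label{lem:apriori}
If $r^2M\ge1$, then
\[
  \E\eta_i(t)\le C,\qquad W(\mu_t,\mu_{t'})\le C|t-t'|,\qquad
  \int_0^\infty\Av_iD_i(t)^2\,dt\le\frac CN .
\]
\end{lemma}

\begin{proof}
The first bound holds because $\mu_0$ is dominated by an invariant measure
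$\bar\nu=\nu[\text{const}]$.

If $|\Phi(\eta+\one_i)-\Phi(\eta)|\le1$ for all $i$ and $\eta$, the same is true
of $P_t\Phi$, where $P_t=e^{tNL}$. By \eqref{eq:inv} with $\psi_i=v^0_i$,
\[
  \E_{\mu_h}\Phi-\E_{\mu_0}\Phi=N\int_0^h\E_{\mu_0}LP_t\Phi\,dt\le hN\sum_i|R_i| .
\]
Contraction and Kantorovich duality give
$W(\mu_{t+h},\mu_t)\le W(\mu_h,\mu_0)\le hN\Av_i|R_i|$. By Taylor's formula,
\begin{equation}\label{eq:R}
  N\Av_i|R_i|\le C\norm{\nabla v^0}_{L^1}+\lambda\norm{\Delta_av^0}_{L^1}
  +\frac CM\norm{v^0}_{W^{3,1}}\le C+\frac C{Mr^2}\le C.
\end{equation}

Next, let $h_t\nu$ be the law of a finite Markov chain with generator $NL$,
where $\nu$ is any positive measure, and let $\mathcal H=\int h_t\log h_t\,d\nu$.
The inequality $x\log(y/x)\le y-x-(\sqrt y-\sqrt x)^2$ gives
\begin{equation}\label{eq:entropy}
  \mathcal H'\le N\int Lh_t\,d\nu-N\mathcal D,\qquad
  \mathcal D=\sum_{\eta\ne\eta'}\nu(\eta)L(\eta,\eta')
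  \bigl(\sqrt{h_t(\eta')}-\sqrt{h_t(\eta)}\bigr)^2 .
\end{equation}
Apply this with $\nu=\bar\nu$, separately for each total number of particles,
and sum. Then $\int Lh_t\,d\bar\nu=0$, $0\le\mathcal H$,
$\mathcal H(0)\le C|\G|$, and
$\mathcal D=\sum_{i,z}p(z)\|(\mu_t^{i+z})^{1/2}-(\mu_t^i)^{1/2}\|_{\ell^2}^2$.
Since $\|\mu_t^j\|=\E g(\eta_j)\le C$, the Cauchy--Schwarz inequality gives
$\sum_iD_i^2\le C\mathcal D$. The last bound follows.
\end{proof}

The canonical measure on a cube is $\nu[\text{const}]$ conditioned on the
number of particles in the cube. The next lemma is a quantitative one-block
estimate, proved by a standard path coupling.

\begin{lemma}\label{lem:block}
Let $Q_i$, $i\in\mathcal P$, be disjoint cubes. Let $\hat\mu$ be obtained from
$\mu$ by resampling each cube independently from the canonical measure with the
same number of particles. If $\Phi$ grows at most linearly and
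$|\Phi(\zeta+\one_j)-\Phi(\zeta+\one_{j'})|\le K_i$ for all $\zeta$ and all
$j,j'\in Q_i$, then
\[
  \abs{\E_\mu\Phi-\E_{\hat\mu}\Phi}\le C\sum_{i\in\mathcal P}K_i\,\ell^{d+1}D_i .
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ generate the chain in which a particle leaves $j\in Q_i$ at
rate $g(\eta_j)$ and moves to a uniformly chosen site of $Q_i$. Started from
$\mu$, this chain converges to $\hat\mu$.

Two copies started from $\zeta+\one_j$ and $\zeta+\one_{j'}$ can be coupled as
a common part $\zeta_t$, which evolves by $\mathcal M$, plus one extra particle
each. An extra particle at $l$ jumps at rate $g(\zeta_l+1)-g(\zeta_l)\ge g_-$.
We may therefore let both extra particles jump to the same uniform site at rate
$g_-$, and stay together afterwards. Hence $\Phi_t=e^{t\mathcal M}\Phi$
satisfies the hypothesis with $e^{-g_-t}K_i$ in place of $K_i$.

By symmetry in $j$ and $j'$,
\[
  \E_\mu\mathcal M\Phi_t=\sum_{i\in\mathcal P}\frac1{2\ell^d}\sum_{j,j'\in Q_i}
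  \sum_\zeta(\mu^j-\mu^{j'})(\zeta)
  \bigl(\Phi_t(\zeta+\one_{j'})-\Phi_t(\zeta+\one_j)\bigr).
\]
Join $j$ to $j'$ by changing one coordinate at a time. Each edge is used by at
most $\ell^{d+1}$ pairs, so
$\ell^{-d}\sum_{j,j'\in Q_i}\|\mu^j-\mu^{j'}\|\le\ell^{d+1}D_i$. It remains to
integrate over $t\in(0,\infty)$.
\end{proof}

The chain $\mathcal M$ preserves order, so the canonical measures increase with
the number of particles. Let $\bar g_n$ be the canonical mean of
$\av{g(\eta)}_i$ with $n$ particles. It follows that
$0\le\bar g_{n+1}-\bar g_n\le g_+\ell^{-d}$. For $u=n\ell^{-d}$ we have
$A(u)=\E\bar g_{n'}$, where $n'$ is the number of particles in $Q_i$ under
$\nu[u]$. Thus
\begin{equation}\label{eq:ens}
  \abs{\bar g_n-A(u)}\le g_+\ell^{-d}\,\E|n'-n|\le C\sqrt u\,\ell^{-d/2}.
\end{equation}

We can now compare $\mu_t$ with a product measure. Given a profile
$0\le\varrho_i\le C$, put
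\[
  Y_i=\E\abs{U_i-\varrho_i},\qquad o_i=\av{|\varrho-\varrho_i|}_i .
\]
Let $\epsilon_i=1$ if $U_i\ge\varrho_i$, and $\epsilon_i=-1$ otherwise. For a
coupling of $\eta\sim\mu_t$ and $\xi\sim\nu[\varrho]$, the lack of order in
$Q_i$ is measured by
\[
  \kappa_i=\E\bigl\langle\abs{\eta-\xi}-\epsilon_i(\eta-\xi)\bigr\rangle_i,
  \qquad 0\le\kappa_i\le C .
\]

\begin{lemma}\label{lem:static}
For all weights $\varphi\ge0$, with $\varphi_i^*=\max_{Q_i}\varphi$,
\begin{equation}\label{eq:upper}
  W_\varphi(\mu_t,\nu[\varrho])\le\Av_i\varphi_i^*\,(Y_i+Ce_i+Co_i).
\end{equation}
For every coupling,
\begin{align}
  \bigl|\E\av{|\eta-\xi|}_i-Y_i-\kappa_i\bigr|&\le C(e_i+o_i),\label{eq:rep1}\\
  \bigl|\E\av{|g(\eta)-g(\xi)|}_i-\E|A(U_i)-A(\varrho_i)|\bigr|
  &\le C(\kappa_i+e_i+o_i).\label{eq:rep2}
\end{align}
\end{lemma}

\begin{proof}
Choose disjoint cubes $Q_i$, $i\in\mathcal P$, that cover all but a fraction
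$d\ell/M\le d\ell N^{-1/2}$ of $\G$. Lemma \ref{lem:block} with
$K_i=2\varphi_i^*$ and Kantorovich duality give
\[
  |\G|\,W_\varphi(\mu_t,\hat\mu_t)\le C\sum_{i\in\mathcal P}\varphi_i^*\ell^{d+1}D_i .
\]
Let $\hat\varrho$ equal $\varrho_i$ on $Q_i$, $i\in\mathcal P$, and $\varrho$
elsewhere. Then
$|\G|W_\varphi(\nu[\hat\varrho],\nu[\varrho])\le\sum_{i\in\mathcal P}\varphi_i^*\ell^do_i$.

To couple $\hat\mu_t$ with $\nu[\hat\varrho]$, first draw the particle numbers
in the cubes and the values at uncovered sites, independently for the two laws.
Then couple the canonical measures monotonically in each cube. The cube $Q_i$
costs at most $\varphi_i^*\ell^d(Y_i+C\ell^{-d/2})$, and an uncovered site $j$
costs at most $C\varphi_j$. Add the three bounds and average over all
translates of $\mathcal P$. A given site belongs to at most a fraction
$\ell^{-d}$ of the translates, and \eqref{eq:upper} follows.

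By independence,
$\E|\av\xi_i-\varrho_i|+\E|\av{g(\xi)}_i-A(\varrho_i)|\le C(\ell^{-d/2}+o_i)$.
This gives \eqref{eq:rep1}, because
$\E\av{|\eta-\xi|}_i-\kappa_i=\E\,\epsilon_i(U_i-\av\xi_i)$.

Since $g$ is increasing and Lipschitz, $\E\av{|g(\eta)-g(\xi)|}_i$ differs from
$\E\,\epsilon_i\av{g(\eta)-g(\xi)}_i$ by at most $g_+\kappa_i$. The sign
$\epsilon_i$ depends only on the number of particles in $Q_i$. Lemma
\ref{lem:block} therefore applies to $\epsilon_i\av{g(\eta)}_i$ with
$K_i=g_+\ell^{-d}$. Together with \eqref{eq:ens}, it allows us to replace
$\av{g(\eta)}_i$ by $A(U_i)$ at the cost $Ce_i$. This proves \eqref{eq:rep2}.
\end{proof}

\section{Error estimate}\label{sec:error}

\begin{theorem}\label{thm:zr}
Assume \eqref{eq:g}, and let $u$ be the entropy solution of \eqref{eq:main}
with $u^0$ satisfying \textnormal{(i)} and \textnormal{(ii)}. Let
$\alpha<d/(4d+8)$ if $k=d$, and $\alpha<d/(10d+12)$ if $k<d$. Then, for all
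sufficiently large $N$, all $\sqrt N\le M\le N$, and every initial law $\mu_0$
with finite first moments, the zero-range process satisfies
\[
  W(\mu_t,\nu[u(t)])\le W(\mu_0,\nu[u^0])+CN^{-\alpha},\qquad t\in[0,T].
\]
The constant $C$ depends on $g$, $p$, $u^0$, $T$ and $\alpha$, but not on $N$,
$M$ or $\mu_0$.
\end{theorem}

\begin{remark}\label{rem:general}
If $\mu_0=\nu[u^0]$, then in particular
$\norm{\E\eta(t)-u(t)}_{L^1}\le CN^{-\alpha}$. Also, the particle system
contracts $W$ and the equation contracts $L^1$. Approximating by smooth data,
we therefore get $\sup_{t\le T}W(\mu_t,\nu[u(t)])\to0$ for every bounded $u^0$,
provided that $W(\mu_0,\nu[u^0])\to0$.
\end{remark}

We take $r=N^{-d/(4d+8)}$ and $\ell=\lceil r^{-4/d}\rceil$ if $k=d$. If $k<d$
we take $r=N^{-d/(10d+12)}$ and $\ell=\lceil r^{-6/d}\rceil$. Then $r^2M\ge1$
and
\begin{equation}\label{eq:par}
  \begin{aligned}
  \ell^{-d/2}&\le r^2,&\quad \ell N^{-1/2}&\le Cr^2&\quad&\text{if }k=d,\\
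  \ell^{-d/2}&\le r^3,&\quad \ell N^{-1/2}&\le Cr^5&&\text{if }k<d.
  \end{aligned}
\end{equation}
Until the end of the proof, $\mu_0$ is given by \eqref{eq:mu0}.

We now define the test functions. Fix $\tau\in[0,T]$ and let
$\theta=\theta_0^m$. Here $\theta_0$ is smooth, increases from $0$ to $1$ on
$[2r,3r]$, decreases to $0$ on $[\tau+3r,\tau+4r]$, is locally constant
elsewhere, and satisfies $|\theta_0'|\le C/r$. Let
$\omega_r=\rho_r^{\otimes(d+1)}$. For parameters
$(s,y,b)\in[r,T+1]\times\T^d\times\R$ put
\begin{gather*}
  \beta=\nabla''v(s,y),\qquad b_x=b+\beta\cdot(x-y),\qquad
  \Sigma=\{x:\ |x-y|_\infty\le2r,\ |b_x|\le2r\},\\
  \varphi(t,x)=\theta(t)\,\omega_r(t-s,x-y)\,\rho_r(b_x).
\end{gather*}
Let $\psi(x)=v(s,y)+b_x$ on $\Sigma$, and $\psi=1/2$ elsewhere. By Lemma
\ref{lem:visc}, $r\le\psi\le C$.

Our first lemma is the doubling of the variables. As in \cite{KRS}, it produces
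a smoothed sign of the difference of the values of $A$.

\begin{lemma}\label{lem:doubling}
For every random density field $U$ with $\sup_t\E\norm{U(t)}_{L^1}<\infty$,
\[
  \iiint\K[U;\psi,\varphi]\,db\,dy\,ds
  \le\int\theta'(t)\,\E\norm{U(t)-B(v(t))}_{L^1}dt+Cr .
\]
\end{lemma}

\begin{proof}
Fix $(t,x)$ and a realization of $U=U(t,x)$, and write $v=v(s,y)$. Define
\begin{gather*}
  G(v)=\int\rho_r(b)\abs{v+b-A(U)}db,\qquad
  S(v)=\int\rho_r(b)\abs{B(v+b)-U}db,\\
  P(v)=\int\rho_r(b)\,q(U,B(v+b))\,db .
\end{gather*}
Then $G'(v)=\int\rho_r(b)\sign(v+b-A(U))\,db$. Hence $|G'|\le1$, $G''\ge0$, and
\begin{equation}\label{eq:SP}
  S'(v)=B'(v)G'(v)+\mathcal O(r),\qquad P'(v)=(f\circ B)'(v)G'(v)+\mathcal O(r).
\end{equation}
We have $\gamma\cdot\beta=0$ and
\[
  \Delta_a\varphi=\theta\bigl[\rho_r(b_x)\Delta_a\omega_r
  +2\rho_r'(b_x)\,a\beta\cdot\nabla_x\omega_r+\rho_r''(b_x)|\beta|_a^2\,\omega_r\bigr].
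\]
Integrate the integrand of $\K$ in $b$, using $b_x$ as the new variable. The
result is
\begin{equation}\label{eq:three}
  S\,\partial_t(\theta\omega_r)+\theta P\,\gamma\cdot\nabla_x\omega_r
  +\lambda\theta\bigl[G\Delta_a\omega_r-2G'a\beta\cdot\nabla_x\omega_r
  +G''|\beta|_a^2\,\omega_r\bigr].
\end{equation}
The last two terms in the bracket are the mixed term and the dissipation of $v$
in \eqref{eq:square}.

Now integrate in $(s,y)$, using $\nabla_{t,x}\omega_r=-\nabla_{s,y}\omega_r$ and
$a\beta=a\nabla v$. Put $Z=G'\Delta_av+G''|\beta|_a^2$. After integration by
parts the bracket becomes
\[
  \bigl(Z-2Z+G''|\beta|_a^2\bigr)\omega_r=-G'\Delta_av\;\omega_r ,
\]
so the terms containing $G''$ cancel exactly. By \eqref{eq:SP} and
\eqref{eq:visc}, the integral of \eqref{eq:three} is
\begin{multline*}
  \iint\theta'\omega_rS+\theta\omega_r
  \bigl(S'\partial_sv+P'\gamma\cdot\nabla v-\lambda G'\Delta_av\bigr)\,dyds\\
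  =\iint\theta'\omega_rS+\theta\omega_r
  \bigl(r^2G'\Delta v+\mathcal O(r)|\nabla_{s,y}v|\bigr)\,dyds .
\end{multline*}
Since $G''\ge0$, we have
$r^2\int\omega_rG'\Delta v\,dy\le r^2\int|\nabla v||\nabla_y\omega_r|\,dy$.
Integrate in $(t,x)$ and use Lemma \ref{lem:visc}. All terms except the first
are then at most $Cr$. In the first, replacing $S(v(s,y))$ by
$|B(v(t,x))-U(t,x)|$ costs at most $Cr\int|\theta'|\,dt\le Cr$.
\end{proof}

Next we prove an approximate version of Lemma \ref{lem:kato} for the particle
system. Set
\[
  \Lambda=\frac1r,\quad\sigma=\frac\Lambda N\quad\text{if }k=d;\qquad\quad
  \Lambda=\frac{1+\lambda|\beta|^2}{r^2},\quad\sigma=\sqrt{\frac\Lambda N}\quad\text{if }k<d .
\]
One lattice step changes $x$ and $b_x$ by at most $r\sigma$. By Lemma
\ref{lem:visc} and \eqref{eq:par}, $\ell\sigma\to0$ uniformly in $(s,y)$. So
$\Sigma$ contains all points within $C\ell$ lattice steps of the spatial support
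of $\varphi$.

\begin{lemma}\label{lem:micro}
The local density $U$ of the particle system satisfies
\[
  \K[U;\psi,\varphi]\ge-CN^{2/m}r^{-d-2}\Lambda
  \int_{s-r}^{s+r}\!\!\int_\Sigma\bigl(e(t,x)+\ell\sigma\bigr)\,dxdt .
\]
\end{lemma}

\begin{proof}
Divide $\varphi$ by $(c/r)^{d+2}$, so that $\varphi=\phi^m$ with $\phi$ smooth
and $0\le\phi\le1$. Then
\begin{equation}\label{eq:flat}
  |\partial_t\varphi|+|\gamma\cdot\nabla\varphi|+\lambda|\Delta_a\varphi|
  \le C\Lambda\phi^{m-2}\le C\Lambda N^{2/m}(\varphi+N^{-1}).
\end{equation}
For the last inequality, distinguish $\phi\ge N^{-1/m}$ from $\phi<N^{-1/m}$. One
lattice step changes $\varphi$ by at most $C\sigma$, and changes each of
$\partial_t\varphi$, $\nabla'\varphi$ and $\lambda\Delta_a\varphi$ by at most
$C\Lambda\sigma$.

Fix $x_*\in I_0$ and write $\varphi_i$, $\psi_i$, and so on, for the values at
$x_i+x_*$. We regard $\Sigma$ as a set of sites in the same way. Taylor's
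formula gives
\begin{equation}\label{eq:taylor}
  N\sum_zp(z)(\varphi_{i+z}-\varphi_i)
  =(\gamma\cdot\nabla\varphi+\lambda\Delta_a\varphi)_i+\mathcal O(\Lambda\sigma).
\end{equation}
Let $\varrho_i=B(\psi_i)$, $\nu=\nu[\varrho]$, and
$\mathcal R(t)=|\G|^{-1}\sum_{i\in\Sigma}(e_i(t)+\ell\sigma)$. Note that
$o_i\le C\ell\sigma$ whenever $Q_i$ meets the support of $\varphi$.

\emph{Step 1: the comparison process.} Let $V$ be a union of disjoint cubes
$Q_i$ that contains every site within the range of $p$ of the spatial support
of $\varphi$. We can arrange that every site within the range of $p$ of $V$
lies in $\Sigma$. On configurations in $V$, consider the chain with generator
$NL_V$, where
\begin{equation}\label{eq:LV}
  L_V\Phi=\E_\nu\bigl[L\Phi\mid\xi_j,\ j\in V\bigr].
\end{equation}
Jumps inside $V$ are unchanged, and the sites outside $V$ act as reservoirs.
Since $\psi$ is affine on $\Sigma$ and $\gamma\cdot\beta=0$, we have $R_i=0$ for
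$i\in V$. By \eqref{eq:inv}, the marginal of $\nu$ on $V$ is stationary for this
chain. (The chain does not explode, and its jump rate has finite mean.)

The function $\Omega(t)=W_{\varphi(t)}(\mu_t,\nu)$ is Lipschitz and vanishes at
$t=s\pm r$. Fix $t$ and an optimal coupling for $\Omega(t)$. Let the pair evolve
from this coupling, using the basic coupling for jumps inside $V$ and
independent moves otherwise. This gives an admissible coupling at all later
times. Every jump that affects the support of $\varphi$ takes place inside $V$.
By Dynkin's formula, \eqref{eq:basic} and \eqref{eq:taylor}, for almost every $t$,
\begin{equation}\label{eq:dini}
  \Omega'(t)\le\Av_i\E\Bigl[\partial_t\varphi_i\abs{\eta_i-\xi_i}
  +(\gamma\cdot\nabla\varphi+\lambda\Delta_a\varphi)_i\abs{g(\eta_i)-g(\xi_i)}\Bigr]
  +C\Lambda\mathcal R .
\end{equation}

\emph{Step 2: the optimal coupling is nearly ordered.} Moving the block average
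onto $\varphi$, and then using optimality and \eqref{eq:upper}, we get
\[
  \Av_i\varphi_i\,\E\av{|\eta-\xi|}_i\le\Omega(t)+C\mathcal R
  \le\Av_i\varphi_iY_i+C\mathcal R .
\]
Comparison with \eqref{eq:rep1} yields
\begin{equation}\label{eq:order}
  \Av_i\varphi_i\kappa_i\le C\mathcal R .
\end{equation}

\emph{Step 3: replacement.} In \eqref{eq:dini} replace $|\eta_i-\xi_i|$ and
$|g(\eta_i)-g(\xi_i)|$ by their block averages. This costs at most
$C\Lambda\mathcal R$. Then apply \eqref{eq:rep1} and \eqref{eq:rep2}. By
\eqref{eq:flat} and \eqref{eq:order}, the terms containing $\kappa_i$ are at most
$C\Lambda N^{2/m}\mathcal R$. Hence
\[
  \Omega'(t)\le\Av_i\E\Bigl[\partial_t\varphi_i\abs{U_i-B(\psi_i)}
  +(\gamma\cdot\nabla\varphi+\lambda\Delta_a\varphi)_i\abs{A(U_i)-\psi_i}\Bigr]
  +C\Lambda N^{2/m}\mathcal R .
\]
The right-hand side no longer involves the coupling. Integrate over
$[s-r,s+r]$ and average over $x_*\in I_0$. Since $f=A$, we have
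$q(U,B(\psi))=|A(U)-\psi|$, and the lemma follows.
\end{proof}

\subsection{Estimates}

It remains to add up the errors in Lemma \ref{lem:micro} and to treat the two
ends of the time interval. Write $\mathcal E(t)=\E\norm{U(t)-B(v(t))}_{L^1}$.

\begin{estimate}\label{est:sum}
$\displaystyle\iiint\K[U;\psi,\varphi]\,db\,dy\,ds\ge-CrN^{2/m}$.
\end{estimate}

\begin{proof}
For fixed $(s,y,x)$, the set of $b$ for which $x\in\Sigma$ has length at most
$4r$. Let $\bar D(s,y)$ be the mean of $D$ over $|t-s|\le r$,
$|x-y|_\infty\le2r$. By Lemma \ref{lem:apriori},
$\|\bar D\|_{L^2}\le CN^{-1/2}$. With all norms taken over
$[r,T+1]\times\T^d$, the integrated error in Lemma \ref{lem:micro} is therefore
at most
\[
  CN^{2/m}\Bigl(\ell^{-d/2}\norm\Lambda_{L^1}+\ell N^{-1/2}\norm\Lambda_{L^2}
  +\ell\norm{\Lambda\sigma}_{L^1}\Bigr).
\]
If $k=d$, the sum in parentheses is at most
$C(r^{-1}\ell^{-d/2}+r^{-1}\ell N^{-1/2}+r^{-2}\ell N^{-1})$.

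If $k<d$, Lemma \ref{lem:visc} gives $\norm\Lambda_{L^1}\le Cr^{-2}$ and
$\norm\Lambda_{L^\infty}\le Cr^{-4}$. Hence $\norm\Lambda_{L^2}\le Cr^{-3}$ and
$\norm{\Lambda\sigma}_{L^1}\le Cr^{-4}N^{-1/2}$. In both cases \eqref{eq:par}
bounds the sum by $Cr$.
\end{proof}

\begin{estimate}\label{est:ends}
We have $\mathcal E(t)\le Cr$ for $t\le3r$, and
\[
  \int_{\tau+3r}^{\tau+4r}|\theta'|\,W(\mu_t,\nu[B(v(t))])\,dt
  \le\int_{\tau+3r}^{\tau+4r}|\theta'|\,\mathcal E(t)\,dt+Cr .
\]
\end{estimate}

\begin{proof}
Independence and the $BV$ bound on $v^0$ give
$\mathcal E(0)\le C(\ell^{-d/2}+\ell/M)\le Cr$. Block averaging contracts the
$\ell^1$ norm, so
\[
  \mathcal E(t)\le\mathcal E(0)+W(\mu_t,\mu_0)+\norm{B(v(t))-B(v^0)}_{L^1}\le C(r+t).
\]

For the second claim, apply \eqref{eq:upper} with unit weights, and with
$\varrho_i$ the cell averages of $B(v(t))$. Then $\Av_iY_i\le\mathcal E(t)$ by
Jensen's inequality, and $\Av_io_i\le C\ell/M$ by the $BV$ bound. Finally,
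$\norm{\theta'}_{L^2}\le Cr^{-1/2}$ and Lemma \ref{lem:apriori} give
\[
  \int|\theta'|\Av_ie_i(t)\,dt\le C\bigl(\ell^{-d/2}+r^{-1/2}\ell N^{-1/2}\bigr)\le Cr .
  \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:zr}}

First apply Lemma \ref{lem:doubling} to the entropy solution $u$, for which
$\K\ge0$ by Lemma \ref{lem:kato}. Both $u$ and $B(v)$ are Lipschitz in time with
values in $L^1$, and $\norm{u^0-B(v^0)}_{L^1}\le Cr$. Hence
\begin{equation}\label{eq:uv}
  \norm{u(\tau)-B(v(\tau))}_{L^1}\le Cr .
\end{equation}

Next apply Lemma \ref{lem:doubling} to the local density $U$. With Estimate
\ref{est:sum} it gives
\[
  \int_{\tau+3r}^{\tau+4r}|\theta'|\,\mathcal E\,dt
  \le\int_{2r}^{3r}\theta'\,\mathcal E\,dt+CrN^{2/m}.
\]
By Estimate \ref{est:ends}, there is a $t\in[\tau+3r,\tau+4r]$ with
$W(\mu_t,\nu[B(v(t))])\le CrN^{2/m}$. The time continuity in Lemmas
\ref{lem:visc} and \ref{lem:apriori}, together with \eqref{eq:uv}, now yields
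\[
  W(\mu_\tau,\nu[u(\tau)])\le CrN^{2/m}.
\]
For $m$ large enough the right-hand side is at most $CN^{-\alpha}$.

The initial law \eqref{eq:mu0} lies within $W$-distance $C(r+1/M)\le Cr$ of
$\nu[u^0]$. Since the dynamics contracts $W$, the theorem follows for every
initial law. \qed

\section{Exclusion processes}\label{sec:ex}

Now let $\eta\in\{0,1\}^\G$, and let $\eta^{ij}$ be $\eta$ with the values at $i$
and $j$ exchanged. The exclusion process has generator $NL$, where
\[
  L\Phi(\eta)=\sum_{i,z}p(z)\,c_{i,i+z}(\eta)\bigl(\Phi(\eta^{i,i+z})-\Phi(\eta)\bigr),
  \qquad c_{ij}(\eta)=\eta_i(1-\eta_j).
\]
The measures $\nu[\varrho]$ are products of Bernoulli laws, $A(u)=u$, and
$f(u)=u(1-u)$. We assume that
\begin{equation}\label{eq:sym}
  p(z)=p(-z)\qquad\text{whenever }z''\ne0 .
\end{equation}
This is no restriction when $k=d$.

\begin{theorem}\label{thm:ex}
Assume \eqref{eq:sym}, and let $0\le u^0\le1$ satisfy \textnormal{(i)} and
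\textnormal{(ii)}. Then the conclusion of Theorem \ref{thm:zr} holds for the
exclusion process, with any $\alpha<d/(4d+8)$ if $k=d$, and any $\alpha<1/40$ if
$k<d$.
\end{theorem}

Remark \ref{rem:general} applies here as well. For $k=d$ we keep the previous
$r$ and $\ell$. For $k<d$ we take $r=N^{-1/40}$ and $\ell=\lceil r^{-9}\rceil$,
so that \eqref{eq:par} still holds. Now $3r\le v\le1-3r$, and hence
$r\le\psi\le1-r$. The one essential difference from Section \ref{sec:error} is
that product measures with affine profiles are no longer locally stationary.

We begin with the counterparts of \eqref{eq:basic} and \eqref{eq:inv}. The basic
coupling uses the same clocks for both copies. A jump attempt is a monotone map
$\mathsf T$, so
$|\mathsf T\eta-\mathsf T\xi|\le\mathsf T(\eta\vee\xi)-\mathsf T(\eta\wedge\xi)$ at
every site. Put $\Gamma_{ij}=c_{ij}(\eta\vee\xi)-c_{ij}(\eta\wedge\xi)$, and note
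that $\Gamma_{ij}-\Gamma_{ji}=|\eta_i-\xi_i|-|\eta_j-\xi_j|$. Using
\eqref{eq:sym}, we obtain
\begin{equation}\label{eq:basicex}
\begin{split}
  \tilde L\sum_i\varphi_i|\eta_i-\xi_i|
  &\le\sum_i\sum_{z''=0}p(z)(\varphi_{i+z}-\varphi_i)\Gamma_{i,i+z}\\
  &\quad+\sum_i|\eta_i-\xi_i|\sum_{z''\ne0}p(z)(\varphi_{i+z}-\varphi_i).
\end{split}
\end{equation}
In particular the dynamics contracts $W$.

Let $\partial_i\Phi=\Phi|_{\eta_i=1}-\Phi|_{\eta_i=0}$. For $\nu=\nu[\psi]$,
expanding $\Phi$ in $\eta_i$ and $\eta_j$ gives
\[
  \E_\nu\bigl[c_{ij}(\Phi(\eta^{ij})-\Phi)\bigr]
  =c_{ij}(\psi)\,\E_\nu\bigl[\partial_j\Phi-\partial_i\Phi
  +(\psi_j-\psi_i)\partial_i\partial_j\Phi\bigr].
\]
Summing, and pairing $(i,j)$ with $(j,i)$ for the symmetric jumps, we find
\begin{equation}\label{eq:invex}
\begin{split}
  \E_\nu L\Phi&=\sum_i(R_i'+R_i'')\,\E_\nu\partial_i\Phi
  -\frac12\sum_i\sum_{z''\ne0}p(z)(\psi_{i+z}-\psi_i)^2\,\E_\nu\partial_i\partial_{i+z}\Phi\\
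  &\quad+\sum_i\sum_{z''=0}p(z)\,c_{i,i+z}(\psi)(\psi_{i+z}-\psi_i)\,
  \E_\nu\partial_i\partial_{i+z}\Phi,
\end{split}
\end{equation}
where
\[
  R_i'=\sum_{z''=0}p(z)\bigl(c_{i-z,i}(\psi)-c_{i,i+z}(\psi)\bigr),\qquad
  R_i''=\sum_{z''\ne0}p(z)(\psi_{i+z}-\psi_i).
\]

In the definition of $D_i$ we replace $\|\mu^j-\mu^{j'}\|$ by
$\|\mu^{jj'}-\mu\|$, where $\mu^{jj'}$ is the law of $\eta^{jj'}$. The canonical
measures are now uniform, and they increase with the number of particles.

\begin{lemma}\label{lem:ex}
Lemmas \ref{lem:apriori} and \ref{lem:block} and the bounds \eqref{eq:upper} and
\eqref{eq:rep1} hold for the exclusion process. Moreover, for $z$ in the support
of $p$, let $\Gamma^z_i$ be the mean of $\Gamma_{j,j+z}$ over all $j$ with
$j,j+z\in Q_i$. Then
\begin{equation}\label{eq:rep3}
  \abs{\E\Gamma_i^z-\E\,q(U_i,\varrho_i)}\le C(\kappa_i+e_i+o_i).
\end{equation}
\end{lemma}

\begin{proof}
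For the time continuity, use \eqref{eq:invex} with $\psi_i=v_i^0$ and
$|\partial_i\Phi|\le1$. The terms with $z''=0$ are at most $C|\G|/N$ by the $BV$
bound. The others are at most $3\sum_i|R_i''|$, because
\[
  \sum_i\sum_{z''\ne0}p(z)(\psi_{i+z}-\psi_i)^2=-2\sum_i\psi_iR_i'' .
\]
As in \eqref{eq:R}, $N\Av_i|R_i''|\le C$. The bound on $D_i$ follows from
\eqref{eq:entropy} with $\nu=\nu[1/2]$, for which
$\mathcal D=\frac12\sum_{i,z}p(z)\|(\mu^{i,i+z})^{1/2}-\mu^{1/2}\|_{\ell^2}^2$.

In Lemma \ref{lem:block} the hypothesis now reads
$|\Phi(\eta^{jj'})-\Phi(\eta)|\le K_i$ for $j,j'\in Q_i$. It is preserved when
$\Phi$ is composed with permutations of the cubes, and it implies
\[
  \abs{\E_\mu[\Phi(\eta^{jj'})-\Phi(\eta)]}\le\tfrac12K_i\|\mu^{jj'}-\mu\| .
\]
The law $\hat\mu$ is obtained by permuting each cube uniformly at random. A
uniform permutation is a product of fewer than $\ell^d$ transpositions.
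Conjugating by an independent uniform permutation, we may assume that each
factor is a uniformly chosen transposition. Telescoping gives
\[
  |\E_\mu\Phi-\E_{\hat\mu}\Phi|
  \le C\sum_{i\in\mathcal P}K_i\ell^{-d}\sum_{j,j'\in Q_i}\|\mu^{jj'}-\mu\| .
\]
The exchange of $j$ and $j'$ is a product of exchanges along a path, in which
each edge is used at most twice. So the triangle inequality and the previous
count of paths complete the proof of Lemma \ref{lem:block}. The proofs of
\eqref{eq:upper} and \eqref{eq:rep1} are unchanged.

Finally, $\Gamma_{jj'}$ differs from $\epsilon_i(c_{jj'}(\eta)-c_{jj'}(\xi))$ by
at most the sum of $|\eta_l-\xi_l|-\epsilon_i(\eta_l-\xi_l)$ over $l=j,j'$. The
canonical mean of $c_{jj'}$ is $f(U_i)+\mathcal O(\ell^{-d})$. The average of
$c_{j,j+z}(\xi)$ differs from $f(\varrho_i)$ by at most $C(\ell^{-d/2}+o_i)$ in
mean. Thus \eqref{eq:rep3} follows in the same way as \eqref{eq:rep2}.
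\end{proof}

Fix $(s,y,b)$ and $x_*$, and define $\nu$, $V$ and $L_V$ as in the proof of Lemma
\ref{lem:micro}. Let $\tilde\nu_t$ be the law of the chain with generator $NL_V$,
started from $\nu$ at time $s-r$. We extend it outside $V$ by independent
variables with law $\nu$. If $k=d$, then $\psi$ is constant on $\Sigma$, and
$\tilde\nu_t=\nu$ by \eqref{eq:invex}. For $k<d$ we use Yau's relative entropy
method \cite{Ya}; compare \cite{JM}.

\begin{estimate}\label{est:tilt}
Let $k<d$ and $|t-s|\le r$. There is a coupling of $\xi\sim\tilde\nu_t$ and
$\xi'\sim\nu$ with $\E\sum_{j\in V}|\xi_j-\xi_j'|\le Cr^3|V|$.
\end{estimate}

\begin{proof}
Write $\tilde\nu_t=h_t\nu$ and $\chi_j=\psi_j(1-\psi_j)\ge r/2$, and let
$\mathcal H$ and $\mathcal D$ be as in \eqref{eq:entropy} for the chain on $V$. On
$V$ we have $R'_i=R''_i=0$, and $\psi$ is constant along jumps with $z''=0$. Also
$\E_\nu\partial_j\partial_l h=\E_\nu[h\,(\xi_j-\psi_j)(\xi_l-\psi_l)]/(\chi_j\chi_l)$.
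Hence \eqref{eq:invex} gives
\begin{equation}\label{eq:source}
  \int L_Vh_t\,d\nu=-\frac12\sum_{z''\ne0}p(z)\Bigl(\frac{\beta\cdot z}{M}\Bigr)^2
  \sum_{j,\,j+z\in V}
  \frac{\E_{\tilde\nu_t}(\xi_j-\psi_j)(\xi_{j+z}-\psi_{j+z})}{\chi_j\chi_{j+z}} .
\end{equation}
Since $|\beta|/M\le r\sigma$, each pair contributes at most $C\sigma^2$ in
absolute value. As $\mathcal H(s-r)=0$, it follows from \eqref{eq:entropy} that
$\int_{s-r}^{s+r}\mathcal D\,dt\le Cr\sigma^2|V|$.

For neighbours $j,j'\in V$ we have $|\nu^{jj'}/\nu-1|\le C\sigma$. Therefore
\[
  \|\tilde\nu_t^{jj'}-\tilde\nu_t\|\le C\sigma
  +C\Bigl(\int\bigl(\sqrt{h_t(\xi^{jj'})}-\sqrt{h_t(\xi)}\bigr)^2d\nu\Bigr)^{1/2},
\]
and the sum of these integrals over all neighbouring pairs is at most
$C\mathcal D$. Let $\tilde D_i$ be the quantity $D_i$ for the law $\tilde\nu_t$.
Summing over the cubes that make up $V$, we conclude that
\begin{equation}\label{eq:Dtilde}
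  \int_{s-r}^{s+r}\sum_i\ell^d\tilde D_i\,dt\le Cr\sigma|V| .
\end{equation}

We now use the sign of \eqref{eq:source}. Pairs that are not contained in one
cube contribute at most $C\sigma^2|V|/\ell$. For a pair in $Q_i$, replacing
$\psi_j$ and $\psi_{j+z}$ by $\psi_i$, in both numerator and denominator, costs at
most $C\sigma^2\cdot\ell\sigma$. The sum of $(\xi_j-\psi_i)(\xi_{j+z}-\psi_i)$
over the pairs in $Q_i$ changes by at most $C$ under an exchange. By Lemma
\ref{lem:block}, its mean equals its canonical mean up to
$C\ell^{d+1}\tilde D_i$. The canonical mean of each term is
\[
  (\av\xi_i-\psi_i)^2+\mathcal O(\ell^{-d})\ge-C\ell^{-d}.
\]
Consequently
$\int L_Vh_t\,d\nu\le C\sigma^2\sum_i\ell^d(\ell^{-1}+\ell\sigma+\ell\tilde D_i)$.

We have $N\sigma^2=\Lambda\le Cr^{-4}$ and $\ell^{-1}+\ell\sigma\le Cr^9$. By
\eqref{eq:entropy} and \eqref{eq:Dtilde},
\[
  \mathcal H(t)\le CrN\sigma^2(\ell^{-1}+\ell\sigma)|V|\le Cr^6|V| .
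\]
Marton's inequality \cite{Ma} states that a law on $\{0,1\}^V$ with entropy
$\mathcal H$ relative to a product measure can be coupled to that measure with
mean Hamming distance at most $(|V|\mathcal H/2)^{1/2}$. This proves the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
We repeat the proof of Lemma \ref{lem:micro} with
$\Omega(t)=W_{\varphi(t)}(\mu_t,\tilde\nu_t)$. If $k<d$, we add $r^3$ to $e_i$ in
the definition of $\mathcal R$. By \eqref{eq:basicex} and Taylor's formula, an
optimal coupling satisfies
\[
  \Omega'(t)\le\Av_i\E\Bigl[(\partial_t\varphi+\lambda\Delta_a\varphi)_i\abs{\eta_i-\xi_i}
  +\sum_{z''=0}p(z)\,z\cdot\nabla\varphi_i\,\Gamma_{i,i+z}\Bigr]+C\Lambda\mathcal R .
\]
Glue this coupling to the one in Estimate \ref{est:tilt}. Replacing $\xi$ by
$\xi'$ changes the right-hand side by at most $C\Lambda\mathcal R$, and the pair
$(\eta,\xi')$ is optimal for $W_{\varphi(t)}(\mu_t,\nu)$ up to $C\mathcal R$. So
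Step 2 again gives \eqref{eq:order}.

Step 3 goes through with \eqref{eq:rep3} in place of \eqref{eq:rep2}. Here we use
that $\sum_{z''=0}zp(z)=\gamma$, and that $|\nabla'\varphi|$ obeys the bound in
\eqref{eq:flat}. Thus Lemma \ref{lem:micro} holds, with $e+r^3$ in place of $e$
when $k<d$. The new term adds $CN^{2/m}r^3\norm\Lambda_{L^1}\le CrN^{2/m}$ to the
error in Estimate \ref{est:sum}. The rest of Section \ref{sec:error} applies as
it stands.
\end{proof}

\section{Concluding remarks}\label{sec:final}

The exponents are limited by Lemma \ref{lem:static}. There the fluctuations
$\ell^{-d/2}$ of a block average are balanced against the error $\ell N^{-1/2}$
allowed by the entropy production. For $k<d$ there is a further loss, because
the test function has to resolve the slope $\beta$. One cannot expect an exponent
above $1/2$, since for independent particles a jump in the data spreads over
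$\sqrt N$ sites. We do not know the optimal exponents.

The lower bound in \eqref{eq:g} excludes bounded jump rates, and removing it would
require a substitute for Lemma \ref{lem:block}. Assumption \eqref{eq:sym} makes the
transverse current of the exclusion process a gradient. Without it one expects
the density-dependent diffusion matrix found in \cite{LSV} for $d\ge3$, and our
argument does not apply.

\end{document}
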